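# The sharp threshold for expanding polynomials over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\in\mathbb F_q[x,y]$ have bounded degree and not be of the form $Q(F(x)+G(y))$ or $Q(F(x)G(y))$. Tao proved, in large characteristic, that $|P(A,B)|\gg q$ whenever $|A||B|\ge Cq^{15/8}$. We replace $15/8$ by $3/2$, show that $3/2$ is optimal, and remove the restriction on the characteristic. We also prove the algebraic regularity lemma with the optimal error $q^{-1/2}$, answering a question of Tao.

## 1. Introduction

Throughout, $k=\mathbb F_q$ has characteristic $p$, and $k_n=\mathbb F_{q^n}$. Functions carry the unnormalised $\ell^2$ norm $\|f\|_2$, and $\|K\|$ is the corresponding operator norm of a matrix. We call $P\in k[x,y]$ *special* if it equals $Q(F(x)+G(y))$ or $Q(F(x)G(y))$ for some $Q,F,G\in k[t]$.

### Previous results

Following work of Bukh and Tsimerman [BT], Tao [T1, Theorem 1] proved that if $P$ is non-special of degree at most $d$ and $p\ge C_d$, then
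$$|P(A,B)|\gg_d q\qquad\text{whenever}\qquad |A||B|\ge C_d\,q^{15/8}.$$
His main tool was an algebraic regularity lemma with error $q^{-1/4}$. He raised the possibility that the true error is $q^{-1/2}$ [T1, Lemma 5 and Example 7]. Pillay and Starchenko, Hrushovski, and Tao extended the lemma to all characteristics, with the same error (see [PS, T2, DT]). To my knowledge, neither exponent has been improved for general finite fields.

The threshold $q^{3/2}$ was known for particular polynomials, such as $x(x+y)$ over prime fields [Sh]. Likewise, incidence bounds as strong as Vinh's point–line bound [V] were known only for particular families of curves; see [Z] for recent results.

Lewko [Lew] recently proved a Szemerédi–Trotter theorem in arbitrary fields. Le Quang-Ham [LQ] extended it to the bound $O((mn)^{2/3}+m+n+mn/p)$ for $K_{s,s}$-free algebraic graphs between planar sets of sizes $m$ and $n$. Combined with the algebra of Section 5, this gives
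$$|P(A,B)|\gg_d\min\{p,\ (|A||B|)^{2/3},\ |A|^2,\ |B|^2\}.$$
For $q=p$, this also reaches the threshold $q^{3/2}$, and it is stronger than Theorem 1 for small sets. It never gives more than $p$ values, so it does not give $|P(A,B)|\gg q$ when $q\neq p$.

### New results

**Theorem 1.** *Let $k$ be any finite field and let $P\in k[x,y]$ be non-special of degree at most $d$. If $A,B\subset k$ and $|A|,|B|>d$, then*
$$|P(A,B)|\gg_d\min\Big\{q,\ \frac{|A||B|}{\sqrt q}\Big\}.$$
*In particular, $|P(A,B)|\gg_d q$ whenever $|A||B|\ge d\,q^{3/2}$.*

Thus $P(A,A)$ has positive density once $|A|\gg q^{3/4}$, in place of $q^{15/16}$. Expansion begins as soon as $|A|$ passes $q^{1/2}$, which is the size of a possible subfield.

The next proposition shows that $q^{3/2}$ cannot be replaced by any function that is $o(q^{3/2})$, even in large characteristic. I do not claim optimality when $q$ is required to be prime, or when $|A|=|B|$ is required.

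**Proposition 2.** *The polynomial $P=xy+y^2$ is non-special. If $r\equiv1\pmod m$ is prime and $q=r^2$, there are $A,B\subset k$ with $|A||B|\ge q^{3/2}/(4m^2)$ and $|P(A,B)|\le q/m$.*

*Proof.* Since $P$ has degree one in $x$, a special form would have $\deg Q=\deg F=1$. The additive form would then have no mixed term. The multiplicative form would make $P(x_0,\cdot)$ constant at the root $x_0$ of $F$. Both are impossible.

Let $\pi:k\to\mathbb F_r$ be $\mathbb F_r$-linear with kernel $\mathbb F_r$. Let $B$ be the subgroup of index $m$ in $\mathbb F_r^\times$, and let $A=\pi^{-1}(B)$. For $a\in A$ and $b\in B$ we have $\pi(ab+b^2)=b\pi(a)\in B$, so $P(A,B)\subset A$. Finally, $|B|=(r-1)/m$ and $|A|=r|B|$. ∎

As in [T1], a subset of $k^a$ is *definable of complexity at most $M$* if $a\le M$ and the set is defined by a first-order ring formula of length at most $M$ with parameters in $k$.

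**Theorem 3 (optimal regularity lemma).** *Let $V,W$ be non-empty and let $E\subset V\times W$, all three being definable of complexity at most $M$. There are partitions $V=\bigcup V_i$ and $W=\bigcup W_j$ into definable sets of complexity $O_M(1)$, with $|V_i|\gg_M|V|$ and $|W_j|\gg_M|W|$, such that*
$$\big\|(1_E-d_{ij})|_{V_i\times W_j}\big\|\ll_M q^{-1/2}\sqrt{|V_i||W_j|},$$
*where $d_{ij}$ is the density of $E$ in $V_i\times W_j$. In particular, for $A\subset V_i$ and $B\subset W_j$,*
$$\big||E\cap(A\times B)|-d_{ij}|A||B|\big|\ll_M q^{-1/2}|V_i||W_j|.\tag{1}$$

**Theorem 4 (omitted values).** *For each $d$ there is $C$ such that every non-special $P\in k[x,y]$ of degree at most $d$ satisfies at least one of the following.*

*(i) There are $A,B\subset k$ with $|A|,|B|\ge q/C$ and $|k\setminus P(A,B)|\ge q/C$.*

*(ii) For all non-empty $A,B\subset k$, we have $|k\setminus P(A,B)|\le Cq^{5/2}/(|A||B|)$.*

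Alternative (iv) of [T1, Theorem 3] is the bound $|k\setminus P(A,B)|\ll q\,(q^{15/8}/(|A||B|))^{1/2}$. For large $q$ it excludes (i), so it can be replaced by (ii). To my knowledge, Theorems 3 and 4 are new even for prime fields.

### Method

The main step is Proposition 6. For matrices whose entries count points, any qualitative saving in the operator norm over the extensions $k_n$ implies a saving of $q^{1/2}$ over $k$ itself. The proof uses Deligne's weights and the linearity of Sawin's complexity bounds [SFFK].

Several ideas are borrowed. The auxiliary norm in Section 2 is a variant of the trace norms of Fouvry, Kowalski and Michel [FKM]. Section 3 is in the spirit of Tao's spectral proof of the regularity lemma [T2], and uses Hankel determinants as in the classical rationality criteria of Kronecker and Borel. The reduction of expansion to incidences follows [RSS], and common components are traced to symmetries as in [PZ].

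## 2. Operator norms of counting kernels

A constructible set $Z\subset\mathbb A^N$ over $k$ has *complexity at most $M$* if $N\le M$ and $Z$ is a Boolean combination of the zero sets of at most $M$ polynomials over $k$ of degree at most $M$.

A *counting kernel of complexity at most $M$* is a sequence of matrices
$$K_n(x,y)=\sum_j\lambda_j\,\#\{z\in k_n^{m_j}:(x,y,z)\in Z_j\},\qquad x\in k_n^a,\ y\in k_n^b,\ n\ge1.\tag{2}$$
Here the $Z_j\subset\mathbb A^{a+b+m_j}$ are constructible over $k$ of complexity at most $M$, and the $\lambda_j$ are non-zero integers with $\sum|\lambda_j|\le M$. The *majorant* $K^+$ of this presentation is obtained by replacing each $\lambda_j$ by $|\lambda_j|$.

Counting kernels are closed under sums, entrywise products, matrix products, transposition $K\mapsto K^*$, and multiplication of $K_n$ by $q^n$. Each operation keeps the complexity $O_M(1)$.

### Cited facts

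Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. We use bounded constructible $\overline{\mathbb Q}_\ell$-complexes on affine spaces over $k$ that are mixed in Deligne's sense, so all weights are integers. The trace function of $\mathcal F$ over $k_n$ is written $t_{\mathcal F,n}$. Let $\mathcal S_a$ be the set of isomorphism classes of simple mixed perverse sheaves on $\mathbb A^a_k$, where "simple" means simple over $k$.

**(S1)** Mixedness is preserved by $\otimes$, $h^*$ and $Rh_!$. On trace functions these act by multiplication, composition with $h$, and summation over the fibres of $h$. For a sheaf of weights at most $0$, the group $H^i_c$ has weights at most $i$. These are the Grothendieck trace formula and [De].

**(S2)** The perverse cohomology sheaves of a mixed complex on $\mathbb A^a_k$ have finite length, with constituents in $\mathcal S_a$. Each $\mathcal F\in\mathcal S_a$ is pure of an integer weight $w(\mathcal F)$. The sheaf $\mathcal H^{-i}(\mathcal F)$ vanishes for $i<0$, has support of dimension at most $i$, and has weights at most $w(\mathcal F)-i$.

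The support of $\mathcal F$ is irreducible over $k$, of dimension $e$ say. For every sufficiently small smooth dense open subset $U$ of the support, $\mathcal F$ is the intermediate extension of $\mathcal L[e]$, where $\mathcal L$ is an irreducible lisse sheaf on $U$, pointwise pure of weight $w(\mathcal F)-e$. See [BBD, §§4.3, 5.1, 5.3].

**(S3)** Each complex $\mathcal F$ on an affine space has a *complexity* $c(\mathcal F)\ge0$, which depends only on its base change to $\bar k$. It is subadditive in distinguished triangles, and on a point it is the total dimension. For polynomial maps $h$ between affine spaces,
$$c(\mathcal F\otimes\mathcal F')\ll c(\mathcal F)c(\mathcal F'),\qquad c(h^*\mathcal F)\ll c(\mathcal F),\qquad c(Rh_!\mathcal F)\ll c(\mathcal F).$$
Moreover $\sum_{\mathcal G}c(\mathcal G)\ll c(\mathcal F)$, where $\mathcal G$ runs with multiplicity over the simple constituents of all perverse cohomology sheaves of $\mathcal F$. The constants depend only on the ambient dimensions and on $\deg h$. See [SFFK, Theorems 1.1 and 6.15].

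The last bound is stated there for constituents over $\bar k$. By subadditivity it also holds for constituents over $k$.

### The self-improvement principle

**Lemma 5.** *Let $\mathcal G_1,\dots,\mathcal G_r\in\mathcal S_a$ be distinct, let $m_1,\dots,m_r$ be non-zero integers, and put $v=\max_i w(\mathcal G_i)$. Then*
$$0<\limsup_{n\to\infty}\ q^{-nv/2}\Big\|\sum_i m_it_{\mathcal G_i,n}\Big\|_2<\infty.$$

*Proof.* Constants in this proof may depend on the sheaves. By (S2), the trace function of $\mathcal H^{-i}(\mathcal G)$ is $O(q^{n(w(\mathcal G)-i)/2})$ and is supported on $O(q^{ni})$ points. Hence $\|t_{\mathcal G,n}\|_2\ll q^{nw(\mathcal G)/2}$. This proves the upper bound. It also lets us assume, for the lower bound, that every $\mathcal G_i$ has weight $v$.

Suppose the support of $\mathcal G_1$ has the largest dimension, $e$. Choose a smooth dense open subset $U$ of this support that avoids all supports different from it. Take $U$ small enough that the $\mathcal G_i$ with the same support as $\mathcal G_1$ restrict to $\mathcal L_i[e]$ as in (S2). These $\mathcal L_i$ are irreducible and pairwise non-isomorphic, and the remaining $\mathcal G_i$ vanish on $U$.

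By purity, $\overline{t_{\mathcal L_j,n}}=q^{n(v-e)}t_{\mathcal L_j^\vee,n}$. So (S1) gives
$$q^{-nv}\sum_{x\in U(k_n)}t_{\mathcal L_i,n}(x)\overline{t_{\mathcal L_j,n}(x)}=\operatorname{tr}(\mathrm{Fr}^n\mid V_{ij})+O(q^{-n/2}),$$
where $V_{ij}=H^{2e}_c(U_{\bar k},\mathcal L_i\otimes\mathcal L_j^\vee)(e)$.

By Poincaré duality, $V_{ij}$ is dual to $\operatorname{Hom}_{U_{\bar k}}(\mathcal L_i,\mathcal L_j)$. Its Frobenius eigenvalues therefore have modulus $1$. The eigenvalue $1$ occurs exactly when $\operatorname{Hom}_U(\mathcal L_i,\mathcal L_j)\neq0$, that is, when $i=j$.

The Cesàro limit of $\operatorname{tr}(\mathrm{Fr}^n\mid V_{ij})$ is the algebraic multiplicity of the eigenvalue $1$. Hence the Cesàro limit of
$$q^{-nv}\sum_{x\in U(k_n)}\Big|\sum_i m_it_{\mathcal G_i,n}(x)\Big|^2$$
is at least $m_1^2>0$. ∎

**Proposition 6.** *Let $K$ be a counting kernel of complexity at most $M$ and let $w\in\mathbb Z$. If $\|K_n\|=o(q^{n(w+1)/2})$ as $n\to\infty$, then $\|K_1\|\ll_M q^{w/2}$.*

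No uniformity is required in the hypothesis.

*Proof.* By inclusion–exclusion we may assume that each $Z_j$ in (2) is $h_j^{-1}(0)$, for a polynomial map $h_j$ of bounded degree into an affine space of bounded dimension. The constant sheaf $\mathcal Z_j$ on $Z_j$ is the pullback under $h_j$ of the skyscraper sheaf at $0$. So $c(\mathcal Z_j)\ll_M1$.

Let $\mathcal F\in\mathcal S_b$, and let $\pi$ and $\rho$ be the projections of $(x,y,z)$ to $x$ and to $y$. By (S1), $K_nt_{\mathcal F,n}$ is the linear combination, with coefficients $\lambda_j$, of the trace functions of $R\pi_!(\mathcal Z_j\otimes\rho^*\mathcal F)$. Decompose these complexes into simple perverse constituents and collect isomorphic terms. By (S3), we obtain integers $m_{\mathcal G}$, almost all zero and independent of $n$, such that
$$K_nt_{\mathcal F,n}=\sum_{\mathcal G\in\mathcal S_a}m_{\mathcal G}\,t_{\mathcal G,n}\quad\text{for all }n,\qquad\sum_{\mathcal G}|m_{\mathcal G}|\,c(\mathcal G)\le C_M\,c(\mathcal F).\tag{3}$$

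By the hypothesis and the upper bound in Lemma 5,
$$\|K_nt_{\mathcal F,n}\|_2=o\big(q^{n(w(\mathcal F)+w+1)/2}\big).$$
The lower bound in Lemma 5 then gives $w(\mathcal G)<w(\mathcal F)+w+1$ whenever $m_{\mathcal G}\ne0$. Weights are integers, so
$$w(\mathcal G)\le w(\mathcal F)+w\qquad\text{whenever }m_{\mathcal G}\neq0.\tag{4}$$

For $f:k^b\to\mathbb C$, define
$$N(f)=\inf\Big\{\sum_i|\mu_i|\,c(\mathcal F_i)\,q^{w(\mathcal F_i)/2}\ :\ f=\sum_i\mu_it_{\mathcal F_i,1}\Big\},$$
where the infimum is over finite sums with $\mu_i\in\mathbb C$ and $\mathcal F_i\in\mathcal S_b$. Define $N$ on functions on $k^a$ in the same way.

The infimum is finite, because skyscraper sheaves give all the delta functions. By (S2), and (S3) applied to the inclusion of a point, $|t_{\mathcal F,1}(y)|\ll c(\mathcal F)q^{w(\mathcal F)/2}$ uniformly in $\mathcal F\in\mathcal S_b$. Thus $N(f)\gg\max|f|$, and $N$ is a norm.

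Now (3) and (4) give $N(K_1f)\le C_Mq^{w/2}N(f)$ for every $f$. The same holds for $K_1^*$, since $\|K_n^*\|=\|K_n\|$. Choose $f\neq0$ with $K_1^*K_1f=\|K_1\|^2f$. Then
$$\|K_1\|^2N(f)=N(K_1^*K_1f)\le C_M^2\,q^wN(f).\qquad∎$$

## 3. A spectral dichotomy

To apply Proposition 6 to a graph, we must first subtract a main term. A universal polynomial in the kernel provides one.

**Proposition 7.** *For every $M\ge1$ there is $\Psi\in\mathbb Q[t]$ with the following property. Let $K$ be a counting kernel of complexity at most $M$, let $0\le s\le M$ be an integer, and suppose that*
$$\operatorname{tr}\Big(\big((K_n^+)^*K_n^+\big)^2\Big)\le Mq^{2ns}\qquad\text{for all }n.\tag{5}$$
*Then, with $T=q^{-s}K_1^*K_1$,*
$$\|K_1-K_1T\Psi(T)\|\ll_Mq^{(s-1)/2}.\tag{6}$$
*In particular, every singular value $\sigma$ of $K_1$ satisfies $\sigma\ll_Mq^{(s-1)/2}$ or $\sigma\gg_Mq^{s/2}$.*

*Proof.* Put $T_n=q^{-ns}K_n^*K_n$, and define $T_n^+$ from $K_n^+$ in the same way. Both matrices are positive semidefinite, and $|T_n|\le T_n^+$ entrywise. So (5) gives
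$$\operatorname{tr}T_n^j\le\operatorname{tr}(T_n^+)^j\le M^{j/2}\qquad(j\ge2).$$

*Step 1: the traces are nearly integers.* Fix $j\ge2$. Expanding (2) gives finitely many constructible sets $Y_\alpha$ and non-zero integers $\mu_\alpha$ such that
$$q^{nsj}\operatorname{tr}T_n^j=\sum_\alpha\mu_\alpha|Y_\alpha(k_n)|,\qquad q^{nsj}\operatorname{tr}(T_n^+)^j=\sum_\alpha|\mu_\alpha||Y_\alpha(k_n)|.$$
The second identity shows that $|Y_\alpha(k_n)|=O(q^{nsj})$ for all $n$. By the Lang–Weil estimate [LW], it follows that $\dim Y_\alpha\le sj$, and that $q^{-nsj}|Y_\alpha(k_n)|$ is within $o(1)$ of an integer. Hence $\operatorname{tr}T_n^j$ is within $o(1)$ of an integer as $n\to\infty$.

*Step 2: an approximate annihilating polynomial.* Let $\tau_1\ge\tau_2\ge\dots\ge0$ be the eigenvalues of $T_n$. Then $\sum\tau_i^2\le M$, so $\tau_i^2\le M/i$. Consider the matrix $H_n=(\operatorname{tr}T_n^{i+j})_{1\le i,j\le r}$. By the Cauchy–Binet formula,
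$$0\le\det H_n=\sum_{i_1<\dots<i_r}\ \prod_a\tau_{i_a}^2\prod_{a<b}(\tau_{i_a}-\tau_{i_b})^2\le M^r\prod_{1\le a<b\le r}\frac Ma=\prod_{b=1}^{r}\frac{M^b}{(b-1)!}.$$
Fix $r=r(M)$ so that the right side is at most $1/2$.

The entries of $H_n$ lie in $[0,M^r]$. By Step 1, $H_n=H_n'+o(1)$ for integer matrices $H_n'$. For large $n$ we therefore have $\det H_n'=0$. So $H_n'$ kills a vector $v=v(n)$ from a finite set $\mathcal V\subset\mathbb Z^r\setminus\{0\}$ that depends only on $M$. With $R_v(t)=\sum_{i=1}^rv_it^i$,
$$\|R_v(T_n)\|^2\le\operatorname{tr}\big(R_v(T_n)^2\big)=v^*H_nv=o(1).$$
Since $\|T_n\|\le\sqrt M$, the non-zero polynomial $R=\prod_{v\in\mathcal V}R_v\in\mathbb Z[t]$ satisfies $\|R(T_n)\|\to0$. It depends only on $M$.

*Step 3: self-improvement.* Write $R=t^mS(t)$ with $m\ge1$ and $S(0)\ne0$. Then $R$ divides $(tS^2)^m$, and $T_n$ is symmetric, so $\|T_nS(T_n)^2\|\to0$. Equivalently, $\|K_nS(T_n)\|=o(q^{ns/2})$.

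Let $D=\deg S$. The matrices $q^{nsD}K_nS(T_n)$ form a counting kernel of complexity $O_M(1)$. Proposition 6 with $w=2sD+s-1$ gives $\|K_1S(T)\|\ll_Mq^{(s-1)/2}$. Writing $S(t)/S(0)=1-t\Psi(t)$, we obtain (6).

Finally, (6) says that $\sigma|1-\tau\Psi(\tau)|\ll_Mq^{(s-1)/2}$, where $\tau=\sigma^2/q^s$. If $\tau$ is small enough in terms of $M$, then $|1-\tau\Psi(\tau)|\ge1/2$. This proves the last assertion. ∎

## 4. A Vinh-type bound for algebraic families of curves

**Theorem 8.** *Let $H(\mathbf x,\mathbf y)$ be a polynomial over $k$ on $\mathbb A^2\times\mathbb A^2$ of degree at most $M$. Let $X,Y\subset\mathbb A^2$ be constructible over $k$ of complexity at most $M$. Assume that, over $\bar k$:*

*(a) $H(\mathbf x,\cdot)$ and $H(\cdot,\mathbf y)$ are non-zero polynomials for all $\mathbf x\in X$ and $\mathbf y\in Y$;*

*(b) $H$ does not vanish identically on any product $\gamma\times\delta$ of irreducible curves with $\gamma$ meeting $X$ and $\delta$ meeting $Y$.*

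*Then for all $X'\subset X(k)$ and $Y'\subset Y(k)$,*
$$\#\{(\mathbf x,\mathbf y)\in X'\times Y':H(\mathbf x,\mathbf y)=0\}\ll_M\frac{|X'||Y'|}q+\sqrt{q|X'||Y'|}.$$

*Proof.* Let $K_n=K_n^+$ be the indicator of $\{H=0\}\cap(X\times Y)$ on $k_n^2\times k_n^2$. By (a), its row and column sums are at most $Mq^n$. We will use Bézout's theorem in this form: any family of plane polynomials of degree at most $M$ has at most $M^2$ isolated common zeros.

Call $\mathbf y,\mathbf y'\in Y$ *linked* if $H(\cdot,\mathbf y)$ and $H(\cdot,\mathbf y')$ both vanish on some irreducible curve $\gamma$ meeting $X$. If they are not linked, these two polynomials have at most $M^2$ common zeros in $X$.

Given $\mathbf y$, there are at most $M$ choices of $\gamma$. For each, the set $\{\mathbf y':H(\cdot,\mathbf y')|_\gamma=0\}$ is cut out by polynomials of degree at most $M$. By (b) it contains no irreducible curve meeting $Y$, so it has at most $M^2$ points in $Y$. Thus each $\mathbf y$ is linked to at most $M^3$ points, and
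$$(K_n^*K_n)(\mathbf y,\mathbf y')\le M^2+Mq^n\,1_{\mathbf y,\mathbf y'\text{ linked}}.\tag{7}$$

Summing squares in (7) gives (5) with $s=2$ and a constant $O_M(1)$. Put $T=q^{-2}K_1^*K_1$. By (7), the entries of $K_1T$ are at most $2M^4/q$. Also $T$ has non-negative entries and column sums at most $M^2$. Together with Proposition 7, this gives
$$\|K_1-K_1T\Psi(T)\|\ll_Mq^{1/2},\qquad 0\le(K_1T^j)(\mathbf x,\mathbf y)\ll_{M,j}q^{-1}\quad(j\ge1).\tag{8}$$
So $K_1$ is the sum of a matrix with entries $O_M(1/q)$ and a matrix of norm $O_M(q^{1/2})$. Pairing with $1_{X'}$ and $1_{Y'}$ finishes the proof. ∎

## 5. Proof of Theorem 1

A non-special polynomial involves both variables. Write $P=\sum_ja_j(x)y^j=\sum_ib_i(y)x^i$. Call $P$ *primitive* if the $a_j$ generate the field $k(x)$ over $k$ and the $b_i$ generate $k(y)$.

By the polynomial form of Lüroth's theorem [Sc, §1.2], a field between $k$ and $k(x)$ that contains a non-constant polynomial equals $k(F)$ for some $F\in k[x]$. Also $k(F)\cap k[x]=k[F]$. Choose a representation
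$$P(x,y)=P_0(F(x),G(y))\tag{9}$$
by polynomials over $k$, with $\deg_xP_0+\deg_yP_0$ minimal. By Lüroth's theorem and minimality, $P_0$ is primitive. It is non-special, and $P_0,F,G$ have degree at most $d$.

Call a value $x_0\in\bar k$ of the first variable *bad* if $P_0(x_0,\cdot)$ is constant. Define bad values of the second variable similarly. A point $x_0$ has $F(x_0)$ bad exactly when $P(x_0,\cdot)$ is constant, and there are at most $d$ such points. The same holds for $G$.

From now on, $a_j$ denotes the coefficients of $P_0$. Let $\Sigma$ be the group of pairs $(\alpha,\beta)$ of invertible affine maps of $\bar k$ such that $P_0(\alpha x,\beta y)=P_0(x,y)$. It is stable under $\operatorname{Gal}(\bar k/k)$.

**Lemma 9.** $|\Sigma|\le d^4$.

*Proof.* The defining identity is a system of equations of degree at most $d$ in the four coefficients of $\alpha$ and $\beta$. Invertibility is automatic, since $P_0$ involves both variables. By Bézout's theorem it suffices to show that $\Sigma$ is finite.

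Suppose that $\Sigma$ is infinite. Let $N\subset\bar k^2$ be the closed subgroup consisting of the translations in $\Sigma$.

*Case 1: $N$ is infinite.* Since $P_0$ is constant on $N$, the identity component $N^0$ is an irreducible curve. It is Galois-stable, so it is the zero set of an absolutely irreducible polynomial $L\in k[x,y]$.

For $h\in N^0$, the polynomial $L(z+h)$ vanishes on $N^0$ and has the same top-degree form as $L$. So it equals $L(z)$. Consequently, for any $z_0\in\bar k^2$, the polynomial $L(z+z_0)-L(z_0)$ vanishes on $N^0$. It also has the same top-degree form as $L$, so it too equals $L(z)$. In particular,
$$L(x,y)=L(x,0)+L(0,y).$$

Every $N^0$-invariant $R\in k[x,y]$ lies in $k[L]$. Indeed, $R-R(0)=LR_1$, where $R_1\in k[x,y]$ is invariant and of smaller degree, and we may induct. Hence $P_0\in k[L]$ is special, a contradiction.

*Case 2: $N$ is finite.* If $(\alpha,\mathrm{id})\in\Sigma$, then $a_j\circ\alpha=a_j$ for all $j$, so $\alpha=\mathrm{id}$ by primitivity. The same holds with the variables exchanged. Thus both projections of $\Sigma$ are injective, and $\alpha$ and $\beta$ have the same order whenever $(\alpha,\beta)\in\Sigma$.

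An affine map of $\bar k$ is a translation exactly when its order divides $p$. So $N$ is the kernel of each of the two slope homomorphisms $\Sigma\to\bar k^\times$. In particular, each slope takes infinitely many values. Conjugation by $(\alpha,\beta)$ preserves $N$ and multiplies its two coordinates by the two slopes. Since $N$ is finite, it must be trivial.

It follows that $\Sigma$ is abelian and that each non-identity element has exactly one fixed point in $\bar k^2$. By commutativity these fixed points coincide. The common fixed point is Galois-invariant, so after a translation over $k$ it is the origin.

Now $\Sigma$ consists of infinitely many maps $(x,y)\mapsto(\lambda x,\mu y)$, with $\lambda^i\mu^j=1$ for every monomial $x^iy^j$ of $P_0$. Two exponent vectors with determinant $\Delta\ne0$ would force $\lambda^\Delta=\mu^\Delta=1$, making $\Sigma$ finite. So all exponent vectors are non-negative integer multiples of a single vector $(i_0,j_0)$. Then $P_0=Q(x^{i_0}y^{j_0})$ is special, a contradiction. ∎

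Put $H((x,x'),(y,y'))=P_0(x,y)-P_0(x',y')$, and define
$$X=\{(x,x'):x,x'\text{ are not bad, and }x'\ne\alpha x\text{ for all }(\alpha,\beta)\in\Sigma\},$$
$$Y=\{(y,y'):y,y'\text{ are not bad}\}.$$
By Lemma 9 and Galois stability, these sets are constructible over $k$ of complexity $O_d(1)$.

**Lemma 10.** *The triple $H,X,Y$ satisfies (a) and (b) of Theorem 8.*

*Proof.* Condition (a) holds because bad values have been removed. For (b), suppose that $H$ vanishes on $\gamma\times\delta$, where the irreducible curves $\gamma$ and $\delta$ meet $X$ and $Y$ respectively.

None of the four coordinates is constant on its curve. For example, suppose $x=x_0$ on $\gamma$, and choose $(y,y')\in\delta\cap Y$. Then $P_0(x',y')=P_0(x_0,y)$ for infinitely many $x'$, so $y'$ is bad, a contradiction. The other three cases are symmetric.

Regard $x$ and $x'$ as elements of the function field $\bar k(\gamma)$. For each $(y_0,y_0')\in\delta$ we have $P_0(x,y_0)=P_0(x',y_0')$. Both $y_0$ and $y_0'$ take infinitely many values. By the Vandermonde determinant, the left sides span the same $\bar k$-space as the $a_j(x)$, and the right sides span the same space as the $a_j(x')$. So the $a_j(x)$ and the $a_j(x')$ generate the same $\bar k$-algebra $R$.

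By primitivity, the fraction field of $R$ is $\bar k(x)$. Some $a_j$ is non-constant, so $x$ is integral over $R$. Hence $\bar k[x]$ is the integral closure of $R$ in its fraction field. The same is true of $\bar k[x']$. Therefore $\bar k[x]=\bar k[x']$, and $x'=\alpha x$ on $\gamma$ for an invertible affine map $\alpha$.

Symmetrically, $y'=\beta y$ on $\delta$ for an invertible affine map $\beta$. Then $(\alpha,\beta)\in\Sigma$, so $\gamma$ does not meet $X$, a contradiction. ∎

*Proof of Theorem 1.* Let $A_0$ and $B_0$ be $F(A)$ and $G(B)$ with the bad values removed. Since $|A|>d$, we have $|A_0|\ge(|A|-d)/d\gg_d|A|$. Similarly $|B_0|\gg_d|B|$.

Let $\mathcal E$ be the number of solutions of $P_0(x,y)=P_0(x',y')$ with $x,x'\in A_0$ and $y,y'\in B_0$. At most $d^4|A_0|$ of the pairs $(x,x')$ lie outside $X$, and each of them contributes at most $d|B_0|$ solutions. Theorem 8 bounds the remaining solutions, so
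$$\mathcal E\ll_d\frac{|A_0|^2|B_0|^2}q+\sqrt q\,|A_0||B_0|.$$
By the Cauchy–Schwarz inequality,
$$|P(A,B)|\ge|P_0(A_0,B_0)|\ge\frac{|A_0|^2|B_0|^2}{\mathcal E}\gg_d\min\Big\{q,\frac{|A||B|}{\sqrt q}\Big\}.$$
For the last assertion, note that $|A||B|\ge dq^{3/2}$ forces $|A|,|B|>d$. ∎

## 6. Proof of Theorem 3

Theorems 3 and 4 are trivial for bounded $q$. So we assume from now on that $q$ is large in terms of $M$ or $d$. Implied constants may depend on that parameter, and "definable" means definable of bounded complexity.

We use three known facts. The first two are due to Chatzidakis, van den Dries and Macintyre [CDM]; see also [T1, §4].

**(D1)** Each non-empty fibre of a definable family has cardinality $\mu q^e+O(q^{e-1/2})$, where $(e,\mu)$ lies in a finite subset of $\mathbb Z_{\ge0}\times\mathbb Q_{>0}$ depending only on the complexity. The set of parameters with a given $(e,\mu)$ is definable.

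**(D2)** A definable set of size $\asymp q^e$ lies in a closed subvariety over $k$ of dimension $e$ and bounded complexity. Every definable set is a Boolean combination of boundedly many sets $\{x:\exists t\in k,\ R(x,t)=0\}$, where $R$ is a polynomial over $k$ of bounded degree.

**(D3)** In every characteristic there are partitions as in Theorem 3 for which (1) holds with $q^{-1/4}$ in place of $q^{-1/2}$ [T1, PS, T2, DT].

We show that the partitions in (D3) already satisfy Theorem 3. Fix $i,j$. By (D1) there is an integer $s$ with $|V_i||W_j|\asymp q^s$, and there is a rational number $\theta$ of bounded height with $d_{ij}=\theta+O(q^{-1/2})$. Put
$$\phi=(1_E-\theta)1_{V_i\times W_j}.$$
It suffices to prove that $\|\phi\|\ll q^{(s-1)/2}$.

*A weak bound.* By (D3), $\big|\sum\phi(v,w)f(v)g(w)\big|\ll q^{s-1/4}$ for indicator functions $f,g$. By convexity the same holds for all real $f,g=O(1)$. Therefore
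$$\|\phi\|^4\le\operatorname{tr}\big((\phi^*\phi)^2\big)=\sum_{v',w'}\phi(v',w')\sum_{v,w}\phi(v,w)\phi(v,w')\phi(v',w)\ll q^{2s-1/4}.\tag{10}$$

*Representation by a counting kernel.* Let $R(x,t)$ have degree at most $D$. Let $Z_0$ be the set of $x$ for which $R(x,\cdot)$ is the zero polynomial. For $x\notin Z_0$, let $\nu_m(x)$ be the number of ordered $m$-tuples of distinct roots of $R(x,\cdot)$ in $k$, and put $\nu_m=0$ on $Z_0$. The indicator of $\{x:\exists t\in k,\ R(x,t)=0\}$ equals
$$1_{Z_0}+\sum_{m=1}^D\frac{(-1)^{m-1}}{m!}\,\nu_m.$$
Each of $1_{Z_0},\nu_1,\dots,\nu_D$ counts the $k$-points in the fibres of a constructible family, and these fibres have bounded size even over $\bar k$.

By (D2), $\phi$ is a polynomial in such indicators. Hence there are a positive integer $m_0=O(1)$ and a counting kernel $K$ of bounded complexity such that $K_1=m_0\phi$, and $K_n^+=O(1)$ entrywise for all $n$. Multiply $K$ entrywise by the indicator of the product of the varieties that (D2) provides for $V_i$ and $W_j$. This leaves $K_1$ unchanged, and $K_n^+$ now has $O(q^{ns})$ non-zero entries. So (5) holds with a bounded constant.

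By Proposition 7, either $\|\phi\|\ll q^{(s-1)/2}$ or $\|\phi\|\gg q^{s/2}$. For large $q$, (10) excludes the second alternative. ∎

The exponent $1/2$ in (1) is optimal. In the Paley graph, cells of size $\gg q$ have $d_{ij}=1/2+o(1)$. By Khintchine's inequality there are signs $g(w)$ such that
$$\sum_{v\in V_i}\Big|\sum_{w\in W_j}(1_E(v,w)-d_{ij})g(w)\Big|\gg q^{3/2}.$$
Splitting $V_i$ and $W_j$ according to signs gives sets $A,B$ with discrepancy $\gg q^{3/2}$.

## 7. Proof of Theorem 4

Keep the notation of Section 5, and let $K_1$ be the indicator of $\{H=0\}\cap(X\times Y)$ over $k$. Let $V$ and $W$ be $F(k)$ and $G(k)$ with the bad values removed. They are definable and have size $\gg q$.

*Step 1: the main term is definable.* For $j\ge1$, the entries of $q^{2j}K_1T^j$ count the points in the fibres of a constructible family. By (8) they are $O(q^{2j-1})$. So (D1) gives
$$qK_1T\Psi(T)=\Phi+O(q^{-1/2})\quad\text{entrywise},$$
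where $\Phi$ is a bounded function on $k^4$ with boundedly many level sets, all definable. A $q^2\times q^2$ matrix with entries $O(q^{-3/2})$ has norm $O(q^{1/2})$. Hence (8) gives
$$\|K_1-\Phi/q\|\ll q^{1/2}.$$

For real functions $f$ and $g$ supported on $V$ and $W$, put
$$r_{f,g}(z)=\sum_{P_0(x,y)=z}f(x)g(y).$$
In the expansion of $\|r_{f,g}\|_2^2$, the terms with $(x,x')\notin X$ contribute $O(\|f\|_2^2\|g\|_2^2)$. This is because those pairs form a graph of bounded degree on $V$, and for each of them the solutions $(y,y')$ form a graph of bounded degree on $W$. Therefore
$$\|r_{f,g}\|_2^2=\frac1q\sum_{x,x',y,y'}\Phi(x,x',y,y')f(x)f(x')g(y)g(y')+O\big(q^{1/2}\|f\|_2^2\|g\|_2^2\big).\tag{11}$$

*Step 2: a counting lemma.* Apply Theorem 3 to each level set of $\Phi$, restricted to $x\in V$ and viewed as a subset of $V\times k^3$. Take the common refinement of the resulting partitions of $V$. By (D1), each cell has size $O(1)$ or $\gg q$. Discard the cells of size $O(1)$ and call the others $V_i$. Do the same with the variable $y$ to obtain cells $W_j\subset W$.

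Suppose that $f$ is supported on some $V_i$, that $g$ is supported on some $W_j$, and that at least one of them has sum zero. By the operator bound in Theorem 3, the sum in (11) is $O(q^{3/2}\|f\|_2^2\|g\|_2^2)$. So
$$\|r_{f,g}\|_2^2\ll q^{1/2}\|f\|_2^2\|g\|_2^2.$$

Let $A'\subset V_i$ and $B'\subset W_j$ have relative densities $\xi$ and $\eta$, and write $r_{ij}=r_{1_{V_i},1_{W_j}}$. We have
$$1_{A'}\otimes1_{B'}-\xi\eta\,1_{V_i}\otimes1_{W_j}=(1_{A'}-\xi1_{V_i})\otimes1_{B'}+\xi1_{V_i}\otimes(1_{B'}-\eta1_{W_j}).$$
Applying the previous bound to both terms on the right gives
$$\|r_{1_{A'},1_{B'}}-\xi\eta\,r_{ij}\|_2^2\ll q^{1/2}|A'||B'|.\tag{12}$$

*Step 3: the dichotomy.* By (D1) there is a constant $C_1\ge1$ such that each $r_{ij}(z)$ is either at most $C_1$ or at least $q/C_1$. The set $Z_{ij}=\{z:r_{ij}(z)\le C_1\}$ is definable, so it has size $O(1)$ or $\gg q$.

Suppose that some $Z_{ij}$ has size $\gg q$. At most $C_1|Z_{ij}|$ pairs in $V_i\times W_j$ are mapped into $Z_{ij}$ by $P_0$. Let $A'$ consist of the $\lfloor|V_i|/(2C_1)\rfloor$ elements of $V_i$ that occur in the fewest such pairs. Then $P_0(A',W_j)$ omits at least half of $Z_{ij}$. So (i) holds, with $A$ and $B$ the preimages in $k$ of $A'$ and $W_j$ under $F$ and $G$.

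Suppose instead that every $Z_{ij}$ has size $O(1)$. To prove (ii) we may assume that $|A||B|\ge q^{3/2}$, so that $|A|,|B|\ge\sqrt q$. By the pigeonhole principle there are $i,j$ for which $A'=F(A)\cap V_i$ and $B'=G(B)\cap W_j$ have sizes $\gg|A|$ and $\gg|B|$.

Each $z\notin Z_{ij}\cup P(A,B)$ contributes at least
$$(\xi\eta q/C_1)^2\gg(|A||B|/q)^2$$
to the left side of (12). Hence
$$|k\setminus P(A,B)|\ll1+\frac{q^{5/2}}{|A||B|}\ll\frac{q^{5/2}}{|A||B|}.\qquad∎$$
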